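\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tO}{\widetilde O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]

\title{Implosion in the 3D Compressible Navier--Stokes--Korteweg Equations for Every Viscosity Exponent}
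\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the three-dimensional Navier--Stokes--Korteweg system with
\[
\mu=\nu\rho^\alpha,\qquad \lambda=2\nu(\alpha-1)\rho^\alpha,\qquad
\kappa=\varepsilon^2\alpha^2\rho^{2\alpha-3},\qquad \nu\ge\varepsilon>0,
\]
and pressure $\rho^\gamma/\gamma$. Gu and Huang proved finite-time implosion for $\gamma<1+2/\sqrt3$ and $\alpha$ below a threshold smaller than $1/2$, where the bulk viscosity is negative. We prove implosion for every $\alpha>0$, provided $\gamma\ge\max\{\gamma_0,\alpha^5\}$ with an absolute constant $\gamma_0$. This includes positive bulk viscosity and the quantum Navier--Stokes equations. The initial data are smooth, bounded away from vacuum and constant outside a ball. Both the density and the physical velocity become unbounded.

The singularity is modelled on an exact self-similar solution of the full system, in which viscosity and capillarity act at leading order. We find it by a two-parameter shooting argument and localize it by correcting finitely many modes.
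\end{abstract}

\tableofcontents

\section{Introduction}
The compressible Navier--Stokes--Korteweg system on $\R^3$ reads
\begin{equation}\label{NSK}
\begin{cases}
\rho_t+\diver(\rho u)=0,\\
(\rho u)_t+\diver(\rho u\otimes u)+\nabla P
=\diver(2\mu\,\mathbf Du)+\nabla(\lambda\diver u)+\diver\mathbf K .
\end{cases}
\end{equation}
Here $\rho$ is the density, $u$ is the velocity, $\mathbf Du$ is the symmetric part of $\nabla u$, and
\[
P=\frac{\rho^\gamma}{\gamma},\qquad
\diver\mathbf K=\rho\nabla\Big(\kappa\Delta\rho+\frac{\kappa'}2|\nabla\rho|^2\Big).
\]
We require $(\rho,u)\to(\rho_*,0)$ as $|x|\to\infty$, with $\rho_*>0$, and take
\begin{equation}\label{coef}
\mu=\nu\rho^\alpha,\qquad \lambda=2\nu(\alpha-1)\rho^\alpha,\qquad
\kappa=\varepsilon^2\alpha^2\rho^{2\alpha-3},\qquad \nu\ge\varepsilon>0 .
\end{equation}
The viscosities satisfy the Bresch--Desjardins relation. The bulk viscosity $\lambda+\frac23\mu$ is nonnegative exactly when $\alpha\ge\frac23$. The case $\alpha=1$ is the quantum Navier--Stokes system.

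Large smooth solutions are known to be global in several regimes. For $\alpha=1$ and $\nu=\varepsilon$, Huang--Meng--Zhang \cite{HMZ} treated the torus and Huang--Gu--Lei \cite{HGL} the whole space. The result of \cite{HGL} allows every $\gamma\ge1$ in two dimensions and $1\le\gamma<8/3$ in three. Gu--Huang--Meng--Zhou \cite{GHMZ} and Huang--Lei--Zhou \cite{HLZ} extended the theory to a range of $\alpha<1$. With vacuum at infinity, Gu--Huang--Lei \cite{GHL} reached $0.6781\ldots<\alpha<1$ and $1\le\gamma\le6\alpha-3$ in three dimensions, under a restriction on $\nu/\varepsilon$.

In the opposite direction, Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} constructed smooth imploding Euler profiles and used them to prove blow-up for constant viscosity. Their method was developed in \cite{BCG,CGSS,SWWZ}, and was carried over to density-dependent viscosity by Chen--Liu--Zhu \cite{CLZ} and to heat-conducting fluids by Gu--Huang \cite{GH2}. The work closest to ours is that of Gu--Huang \cite{GH}, who proved implosion for \eqref{NSK}--\eqref{coef} when
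\begin{equation}\label{old}
1<\gamma<1+\frac2{\sqrt3},\qquad 0<\alpha<\alpha^*(\gamma)<\frac12,
\end{equation}
apart from at most countably many $\gamma$. All these constructions treat viscosity as a decaying perturbation of an Euler profile, and this is what restricts the exponents. Gu and Huang ask whether solutions are global or blow up for the remaining values of $\alpha$. To our knowledge, no interior blow-up for \eqref{NSK}--\eqref{coef} was known with $\alpha\ge\frac12$.

We show that blow-up occurs for every $\alpha>0$ once $\gamma$ is large. We use no Euler profile, and construct instead a backward self-similar solution of \eqref{NSK} itself. Such solutions were studied for related viscous models by Germain--Iwabuchi--L\'eger \cite{GIL}, who ruled them out under smallness or integrability assumptions.

\subsection{Equations for the Effective Velocity}
Let $d_\pm=\nu\pm\sqrt{\nu^2-\varepsilon^2}$ and $v_\pm=u+d_\pm\alpha\rho^{\alpha-2}\nabla\rho$. A common dilation of $t$ and $x$ multiplies $\nu$ and $\varepsilon$ by the same factor. In the proofs we therefore assume
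\[
\alpha d_+=1,\qquad \beta:=\alpha d_-\in(0,1].
\]
Put $\sigma=\log\rho$ and $v=v_+=u+\rho^{\alpha-1}\nabla\sigma$. For smooth positive densities, \eqref{NSK} is equivalent to the following system; see \cite[Lemma 8.2]{GHMZ} and \cite[Section 1.1]{GH}:
\begin{equation}\label{eff}
\begin{aligned}
\sigma_t+v\cdot\nabla\sigma+\diver v&=\rho^{\alpha-1}(\Delta\sigma+\alpha|\nabla\sigma|^2),\\
\rho(v_t+u\cdot\nabla v)+\nabla P&=\diver\big(\rho^\alpha[\nu\nabla v+(\nu-d_+)(\nabla v)^t]\big)\\
&\quad+(\alpha-1)d_-\nabla(\rho^\alpha\diver v).
\end{aligned}
\end{equation}
We abbreviate it as $\partial_tZ=\cF(Z)$, with $Z=(\sigma,v)$. The second-order part of $\cF$ is
\[
\rho^{\alpha-1}\big(\Delta\sigma,\ \nu\Delta v+(\beta-\nu)\nabla\diver v\big),
\]
so the system is strongly parabolic for every $\alpha>0$. For spherically symmetric fields, the second equation becomes
\begin{equation}\label{rad}
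v_t+u\cdot\nabla v+\rho^{\gamma-1}\nabla\sigma
=\beta\rho^{\alpha-1}\big[\nabla\diver v+\nabla\sigma\cdot\nabla v+(\alpha-1)(\diver v)\nabla\sigma\big].
\end{equation}

\subsection{Self-similar Analysis}
All terms of \eqref{NSK} balance for the exponents
\begin{equation}\label{ab}
a=\frac1{\gamma-\alpha},\qquad b=\frac{1+(1-\alpha)a}2 .
\end{equation}
For $t<0$ and $y=|x|/(-t)^b$, we look for a solution
\begin{equation}\label{ansatz}
\bar\rho=(-t)^{-a}R(y),\qquad \bar u=l(y)\frac xt,\qquad \bar v=k(y)\frac xt .
\end{equation}
Set
\[
S=\log R,\quad \omega=l-k,\quad D=3k+yk',\quad \xi=y^2R^{1-\alpha},\quad q=b-l-\alpha\beta\omega .
\]
After division by $x/t^2$, equation \eqref{rad} reads
\[
-(k+byk')+l(k+yk')+R^{1/a}\omega=-\beta\big[yD'/\xi+\omega(k+yk')+(\alpha-1)\omega D\big].
\]
Together with the definition of $v$ and the continuity equation, this gives the profile system
\begin{equation}\label{ODE}
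\begin{aligned}
yS'&=\xi\omega,\qquad yl'=a-3l+(b-l)\xi\omega,\qquad yk'=D-3k,\\
\beta yD'&=\xi\big[qD-(3b-1-2l-2\beta\omega)k-R^{1/a}\omega\big].
\end{aligned}
\end{equation}

\subsection{Main Results}
\begin{theorem}\label{main}
There is an absolute constant $\gamma_0$ with the following property. Let $\nu\ge\varepsilon>0$, $\rho_*>0$, and
\[
\alpha>0,\qquad \gamma\ge\max\{\gamma_0,\alpha^5\}.
\]
Define $a,b$ by \eqref{ab}.
\begin{enumerate}
\item[(i)] There is a smooth, spherically symmetric pair $(\bar R,\bar U)$ on $\R^3$ such that
\[
\big((-t)^{-a}\bar R,\ (-t)^{b-1}\bar U\big)\big(x/(-t)^b\big)
\]
solves \eqref{NSK}--\eqref{coef} for $t<0$. It satisfies $\bar R>0$ and $\nabla\bar U(0)=-\frac a3\mathbb I$. At infinity, $|x|^{a/b}\bar R$ has a positive limit and $\bar U=O(|x|^{1-1/b})$.

\item[(ii)] For every sufficiently small $T>0$ there are spherically symmetric data with
\[
\rho_0-\rho_*,\ u_0\in C_c^\infty(\R^3),\qquad \inf\rho_0>0,
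\]
whose solution is smooth on $[0,T)$ and has $(\rho-\rho_*,u)\in C([0,T);H^K)$ for all $K$. As $t\to T^-$,
\begin{equation}\label{conv}
\big((T-t)^a\rho,\ (T-t)^{1-b}u\big)\big(t,(T-t)^b\,\cdot\,\big)\longrightarrow(\bar R,\bar U)
\quad\text{in }C^1_{\rm loc}(\R^3).
\end{equation}
In particular, $\rho(t,0)\to\infty$ and $\sup_{|x|\le r}|u(t,x)|\to\infty$ for every $r>0$. The latter also holds for $v_+$ and $v_-$.

\item[(iii)] The implosion is stable up to finitely many directions, without symmetry. More precisely, there is a finite-dimensional space $\cV\subset C_c^\infty(\R^3;\R^4)$ with the following property. For each $z_0\in C_c^\infty(\R^3;\R^4)$ of sufficiently small $C^3$ norm there is $\psi\in\cV$ such that the solution with data $(\log\rho_0,v_+|_{t=0})+z_0+\psi$ has the regularity and the blow-up behavior stated in {\rm(ii)}.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem covers all $\alpha>0$, but its range of $\gamma$ is disjoint from \eqref{old}. We have not computed $\gamma_0$, and the proof gives a very large value. The energy of \eqref{ansatz} in $|x|\le(-t)^b$ scales like $(-t)^{a(\gamma+3-6\alpha)/2}$. The best statement suggested by scaling is therefore blow-up for all $\gamma>\max\{1,6\alpha-3\}$. We neither prove nor disprove it.
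\end{remark}

\begin{corollary}\label{cor}
For every $\gamma\ge\gamma_0$, the three-dimensional quantum Navier--Stokes equations ($\alpha=1$, $\nu=\varepsilon$) have finite-time singularities arising from smooth data of finite relative energy, bounded away from vacuum. The same holds for all $\alpha\in(0,1]$ and $\nu\ge\varepsilon>0$.
\end{corollary}

Thus an upper bound on $\gamma$ is necessary in the three-dimensional theorems of \cite{HGL,HLZ}, although none is needed in the two-dimensional theorem of \cite{HGL}.

\section{Notation and Sketch of the Proof}
\subsection{Notation}
In Section \ref{S3}, $\gamma$ is large and $L=\log\gamma$. All constants there are absolute; in particular they do not depend on $\alpha\in(0,\gamma^{1/5}]$ or $\beta\in(0,1]$. We use the following conventions.
\begin{itemize}
\item $F\lesssim F'$ means $F\le CL^CF'$, and $F=\tO(F')$ means $|F|\lesssim F'$.
\item $o(1)$ denotes a quantity that is $O(\gamma^{-c})$ for some absolute $c>0$. Hence $\tO(1)\,o(1)=o(1)$.
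\end{itemize}
From Section \ref{S4} on, the physical parameters and the profile are fixed, and constants may depend on them. We write $\cC^0=C^{1/2,1/4}$ and $\cC^2=C^{5/2,5/4}$ for the parabolic H\"older spaces. We fix a smooth radial $\chi$, equal to $1$ on $B_1$ and supported in $B_2$, and put $\chi_r(x)=\chi(x/r)$.

\subsection{Sketch of the Proof}
The guiding picture is the collapse of a cavity, studied by Rayleigh \cite{Ray} for a liquid and by Hunter \cite{Hun} for a compressible fluid. When $\gamma$ is large, the fluid is almost pressureless for $R<1$ and almost incompressible near $R=1$. Our profile has a core of density $e^{-\theta}$, with $\theta$ small, which plays the role of the cavity. Across a viscous front the density rises to about $1$, and beyond the front it decreases.

The proof has three steps.
\begin{itemize}
\item We shoot from the origin with the two parameters $\theta$ and $k(0)$, and stop a trajectory when it meets an explicit closed set $\cE$. The sign structure of \eqref{ODE} makes the stopping point continuous, as in Wa\.zewski's method \cite{Waz}.
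\item Trajectories can stop in four ways. The two extreme values of $k(0)$ give opposite exits. For large $\theta$, the density cannot turn upward again far from the front. For small $\theta$, it cannot fall toward vacuum. A planar topological argument, in the tradition of McLeod--Serrin \cite{MS}, then gives a trajectory that never stops.
\item We connect the resulting solution to $(\rho_*,0)$. As in \cite{MRRS,BCG,GH}, this requires adjusting finitely many modes. Since \eqref{eff} is parabolic at leading order, Schauder estimates and a contraction argument suffice.
\end{itemize}
Section \ref{S3} constructs the profile, Section \ref{S4} contains the linear analysis, and Section \ref{S5} proves the theorem. The classical results we use are stated in the Appendix.

\section{Construction of the Profile}\label{S3}
\begin{proposition}\label{profile}
If $\gamma\ge\max\{\gamma_0,\alpha^5\}$, then \eqref{ODE} has a solution on $[0,\infty)$ that is even and analytic near $0$, with $l(0)=a/3$ and $k(0)>0$. Moreover $y^{1/b}(|k|+|l|)$ is bounded, and $y^{a/b}R$ has a positive limit as $y\to\infty$.
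\end{proposition}

\subsection{Parameter Hierarchy and Basic Identities}
We prescribe $S(0)=-\theta$, $l(0)=a/3$, $k(0)=k_0$ and $D(0)=3k_0$, where
\[
(\theta,k_0)\in\mathcal D:=[\gamma^{-1/3},\gamma^{-2/9}]\times[0,a/3].
\]
Let $\eta=\gamma^{-0.21}$. Then
\begin{equation}\label{hier}
a\gamma=1+o(1),\qquad b=\tfrac12+o(1),\qquad
(1+\alpha)\eta+\frac\theta\eta+\frac{\eta^2}\theta+\frac a{\theta^2}=o(1).
\end{equation}

Near the origin, integrate the equations for $S$ and $D$ and use
\[
k=y^{-3}\int_0^ys^2D\,ds,\qquad l=y^{-3}\int_0^ys^2\big(a+(b-l)\xi\omega\big)\,ds .
\]
Since $\xi=O(y^2)$, this defines a contraction for $(S,l,D)$ among bounded even holomorphic functions on a small disc. So there is a unique local solution, and it depends continuously on $(\theta,k_0)$. It continues as long as $S,k,l$ stay bounded, because the equation for $D$ is linear in $D$.

Where $q>0$, put
\[
f=\frac{(3b-1-2l-2\beta\omega)\,k}{q}.
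\]
If $|k|,|l|\le2\eta$, then $q=\frac12+o(1)$ and $f=(1+o(1))k$. From \eqref{ODE},
\begin{align}
y\omega'&=a-D+\big((b-l)\xi-3\big)\omega,\label{om}\\
\beta yD'&=\xi\big[q(D-f)-R^{1/a}\omega\big].\label{Deq}
\end{align}
The equations for $S$ and $l$ give $\big((b-l)Ry^3\big)'=(3b-a)Ry^2$. Hence
\begin{equation}\label{mass}
b-l=\frac{3b-a}{Ry^3}\int_0^yRs^2\,ds>0,\qquad
y\frac d{dy}\log\big((b-l)Ry^{a/b}\big)=\frac{(3b-a)\,l}{b(b-l)} .
\end{equation}

Next define $P=R^\gamma/\gamma$, $H=R^{1/a}/\gamma$ and
\begin{equation}\label{G}
\cG=(b-l)\xi k-\beta D-H,\qquad
G=R^\alpha\cG=(b-l)Rky^2-\beta R^\alpha D-P .
\end{equation}
Differentiation gives
\[
\frac{G'}{Ry}=k(l+2b-a)+(b-l)(D-3k)-\alpha\beta\omega D-\frac{\beta yD'}{\xi}-R^{1/a}\omega .
\]
Inserting the last equation of \eqref{ODE} and $2b-1=(1-\alpha)a$, we obtain
\begin{equation}\label{Gprime}
G'=Rky\,(2l-2\beta\omega-\alpha a).
\end{equation}
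Finally, $A=y^3k$ and $B=y^3l$ satisfy
\begin{gather}
A'=y^2D,\qquad B'=ay^2+(b-l)\xi y^2\omega=ay^2+(b-l)y^3S',\label{AB}\\
(B+\beta A)'=y^2\big[a+(b-l)\xi l-H-\cG\big].\label{sum}
\end{gather}

Let $\phi(k)=\min\{a,(k-3a)_+/10\}$. In the phase space $\{l<b\}$ consider the closed sets
\begin{align*}
E_+&=\{\omega\ge0,\ D\le\phi(k)\}\cup\{k\le0\}, &
E_-&=\{\omega\le0,\ D\ge\max(a,f)\},\\
E_0&=\{\omega=0,\ D\le a\}, &
E_1&=\{y^{1/b}l\le-10a\},
\end{align*}
and let $\cE$ be their union. Let $Y=Y(\theta,k_0)\in[0,\infty]$ be the supremum of those $y$ for which the solution exists and avoids $\cE$ on $[0,y]$. For $k_0=0$ the initial state lies in $E_+$, and for $k_0=a/3$ it lies in $E_-$; we set $Y=0$ in both cases. For $0<k_0<a/3$ we have $Y>0$ and $\omega(0)>0$. The next two lemmas concern this last case. They show in particular that if $Y<\infty$, the solution extends past $Y$ and its state at $Y$ belongs to $\cE$.

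\subsection{Estimates While the Density Increases}
Let $y_1$ be the smaller of $Y$ and the first zero of $\omega$.

\begin{lemma}\label{rise}
We have $y_1\le C\sqrt L$. On $[0,y_1]$,
\begin{equation}\label{est1}
0<k\le l\le\theta,\qquad -\theta\le S\le CaL,\qquad H\lesssim\theta,\qquad -3a\le G\lesssim\theta^2,
\end{equation}
and $l(y)\ge0.9a$ implies $y^2>3$. If $\omega(y_1)=0$, then $D(y_1)\ge a$. If in addition $D(y_1)<f(y_1)$, then
\begin{equation}\label{front}
B(y_1)\ge\theta/4,\qquad |S(y_1)|\le CaL .
\end{equation}
\end{lemma}

\begin{proof}
We work on $I=[0,\min(y_1,L)]$. There $\omega\ge0$ and $D\ge0$. So $R,A,B$ are nondecreasing and $0<k\le l<b<1$.

\smallskip\noindent\textbf{Step 1: pointwise bounds.}
We have $-2a\le G(0)\le0$, and \eqref{Gprime} gives $G'\ge-\alpha aRky$. Since $D\ge0$, \eqref{G} yields
\[
P\le Rky^2-G\le2a+2RL^2 .
\]
Hence $S\le CaL$. By \eqref{mass} and the monotonicity of $R$,
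\[
a/3\le l\le a/3+b(S+\theta)\le\theta .
\]
Thus $R^\alpha=1+o(1)$ and $\xi=(1+o(1))y^2$. The other bounds in \eqref{est1} now follow from \eqref{Gprime} and $P\le Rky^2-G$.

By \eqref{AB}, $B'\le ay^2+0.6\,yB$, so $l\le\frac a3e^{0.3y^2}$. Therefore $l\ge0.9a$ forces $y^2>3$. Also, for $y\le1$ we have $l\le a$, $S\le-\theta+a$ and $P<a^3$. If $\omega(y_1)=0$, then $\omega'(y_1)\le0$, and \eqref{om} gives $D(y_1)\ge a$.

\smallskip\noindent\textbf{Step 2: the region of negligible pressure.}
Let $y_0$ be the last point of $I$ with $P\le a^3$. For $1\le y\le y_0$, the monotonicity of $B$ gives $\sup_{[0,y]}l\le3y^3l(y)$. Since $k\le\theta$, \eqref{Gprime} implies
\begin{equation}\label{small}
H+\cG\le o(1)\,l\qquad(1\le y\le y_0).
\end{equation}
By \eqref{sum} and $A\le B$, we get $(B+\beta A)'\ge0.2\,y(B+\beta A)$ on this interval. Since $B(1)\ge a/3$ and $B+\beta A\le L^3$, it follows that $y_0\le C\sqrt L$.

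Suppose that $y_0=y_1$ and $\omega(y_1)=0$. If $k(y_1)<0.9a$, then $f<a\le D$ at $y_1$. Otherwise $y_1^2>3$, and \eqref{G} and \eqref{small} give $\beta D\ge(\frac32-o(1))k>f$. In both cases $D(y_1)>f(y_1)$, so the lemma holds when $y_0=y_1$.

\smallskip\noindent\textbf{Step 3: the front.}
Suppose that $y_0<y_1$. Then $P(y_0)=a^3$ and $y_0>1$, and $|S|\le CaL$ on $I\cap[y_0,\infty)$. By \eqref{AB},
\[
B(y_0)\ge\tfrac13\big(S(y_0)-S(1)\big)\ge\theta/4,\qquad
B=B(y_0)+\tO(a)\quad\text{on }I\cap[y_0,\infty).
\]
It remains to show that $y_1<y_0+3$. Assume the contrary.

At some point of $[y_0,y_0+1]$ we have $S'=\tO(a)$, and hence $B-A=\tO(a)$. Since $A$ is nondecreasing and $A\le B$, we get $A=B(y_0)+\tO(a)$ on $[y_0+1,y_0+3]$. So $f\ge f_*$ on this interval, for some $f_*\gtrsim\theta$. Moreover $D=A'/y^2=\tO(a)$ at some point of $[y_0+1,y_0+2]$. By \eqref{Deq}, $D'\le-f_*/5$ whenever $D\le f_*/2$. Therefore $D$ becomes negative before $y_0+3$, a contradiction.
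\end{proof}

\subsection{Estimates While the Density Decreases}
Assume now that $Y>y_1$. Then $\omega=0$ and $a<D<f$ at $y_1$. So \eqref{front} holds, $y_1^2>3$, and $\omega'(y_1)<0$. By \eqref{om}, the next zero of $\omega$ would have $D\le a$ and would lie in $E_0$. Hence, on $(y_1,Y)$,
\begin{equation}\label{box}
\omega<0,\qquad k>0,\qquad l>-10a\,y^{-1/b},\qquad D<\max(a,f).
\end{equation}

\begin{lemma}\label{fall}
For $y_1\le y\le Y$ with $y<\infty$,
\begin{gather}
y^{1/b}(k+|l|)\lesssim\theta,\qquad H\lesssim\theta,\qquad |\cG|\lesssim\theta^2,\qquad
\xi=(1+o(1))y^{1/b},\label{est2}\\
\xi k\le C(H+\cG+a).\label{est3}
\end{gather}
There is $\delta\in(0,1]$, with $\delta\gtrsim1$, such that in this range
\begin{equation}\label{lower}
l\gtrsim\theta\quad\text{if }y\le y_1+\delta,\qquad\qquad
\cG\gtrsim\theta^2\quad\text{if }y\ge y_1+\delta .
\end{equation}
\end{lemma}

\begin{proof}
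We make the bootstrap assumption $y^{1/b}k\le\eta$, which holds strictly at $y_1$. By \eqref{box}, $|l|,|\omega|\le2\eta y^{-1/b}$. The second identity in \eqref{mass} then gives
\begin{equation}\label{Sdecay}
S(y)-S(s)=-\frac ab\log\frac ys+O(\eta s^{-1/b}),\qquad y_1\le s\le y .
\end{equation}
Take $s=y_1$ and put $J=R^\alpha y^{\alpha a/b}$. We obtain
\[
\xi=(1+o(1))y^{1/b},\qquad J=1+o(1),\qquad yJ'/J=\alpha(\xi\omega+a/b)=o(1).
\]
The function $H$ is decreasing, so $H\lesssim\theta$. Taking $s=\gamma$ in \eqref{Sdecay} gives $H(y)\le CH(\gamma)(y/\gamma)^{-1/b}$ for $y\ge\gamma$. Thus $\int H\,dy/y\lesssim\theta$.

Let $g=y^{\alpha a/b}G=J\cG$. By \eqref{G} and \eqref{Gprime},
\[
yg'=J\xi k\Big[\Big(2-\frac{\alpha a}b\Big)l-2\beta\omega\Big]-\frac{\alpha a}b\,J(\beta D+H).
\]
Since $D=3k+yk'$, an integration by parts gives $\int_{y_1}^yJD\,ds/s=O(\eta)$. As $\alpha\eta=o(1)$, we conclude that
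\begin{equation}\label{gint}
g(y)=g(y_1)+\int_{y_1}^yJ\xi k\Big[\Big(2-\frac{\alpha a}b\Big)l-2\beta\omega\Big]\frac{ds}s+o(1)\,a .
\end{equation}
In particular $\cG=O(\eta^2)$.

By \eqref{G} and \eqref{box},
\begin{equation}\label{kbound}
\big((b-l)\xi-1.1\big)k\le H+\cG+a .
\end{equation}
Since $(b-l)\xi\ge1.4$, this proves \eqref{est3}. It follows that $y^{1/b}k\lesssim\theta$, which improves the bootstrap assumption by \eqref{hier}. Inserting the improved bound into \eqref{gint} gives $|\cG|\lesssim\theta^2$.

By \eqref{AB}, $B'\ge-\tO(\theta)$ for $y\le y_1+1$. So $B\ge\theta/8$ for $y\le y_1+\delta$, with some $\delta\gtrsim1$. Now consider the integrand in \eqref{gint}. Where $l\ge0$, it is at least $\xi kl\ge\xi l^2$. Where $l<0$, it is at least $-\tO(a\theta)s^{-1/b}$. Since $g(y_1)\ge-4a$ and $a=o(1)\theta^2$, the second bound in \eqref{lower} follows.
\end{proof}

\subsection{Continuity of the Exit Point}
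\begin{lemma}\label{cont}
The function $Y$ and the state at $Y$ are continuous at every point of $\mathcal D$ where $Y<\infty$. Moreover:
\begin{enumerate}
\item[(a)] the state at $Y$ never lies in $E_+\cap E_-$;
\item[(b)] if it lies outside $E_+\cup E_-\cup E_1$, then $\omega(Y)=0$ and $Y\ge\gamma^{0.49}\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\cE$ is closed, $Y$ is lower semicontinuous. For upper semicontinuity it suffices to show that, immediately after $Y$, the trajectory either enters the interior of $\cE$ or has crossed $\{\omega=0,\ D<a\}$ transversally.

We first list the possible exits with $Y>0$. Let $Y=y_1$. If $\omega(Y)>0$, then $D=\phi(k)$. If $\omega(Y)=0$, Lemma \ref{rise} shows that either the state is in $E_-$, or $k\gtrsim\theta$ and $D=a=\phi(k)$. Now let $Y>y_1$. A state with $\omega=0$ and $D=a<f$ is impossible at $Y$. Indeed, \eqref{om} and \eqref{Deq} would give $\omega'=0$ and $y\omega''=-D'>0$, contradicting $\omega<0$ on $(y_1,Y)$. Hence the following cases are exhaustive.

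\smallskip\noindent\textbf{Case 1: $Y=0$.}
If $k_0=0$, the last equation of \eqref{ODE} gives $D<0$ for small $y>0$, while $\omega>0$. If $k_0=a/3$, it gives $D>a>f$ for small $y>0$, and then $\omega<0$ by \eqref{om}.

\smallskip\noindent\textbf{Case 2: $Y=y_1>0$ and $D=\phi(k)$.}
If $k\le3a$, then $D=0$ and $k'<0$, and $D'<0$ by \eqref{Deq}. If $k>3a$, then $Y^2>3$ and $0\le D\le k/10$. So $yD'\le-k$, whereas the right derivative of $\phi(k)$ is at most $0.3k/y$ in modulus. In both cases $D<\phi(k)\le a$ just after $Y$. Then $\omega>0$ there by \eqref{om}.

\smallskip\noindent\textbf{Case 3: $Y>y_1$ and $k=0$.}
By \eqref{lower}, $\cG>0$ at $Y$. So $D<0$ by \eqref{G}, and $k'<0$.

\smallskip\noindent\textbf{Case 4: $Y>0$ and the state is in $E_-$.}
Here $k>0$ by Case 3, and $D'\ge0$ by \eqref{Deq}. Suppose that $D=f$. Then $yk'=-(2+o(1))k$, and $yl'$ and $y\omega'$ are $\tO(\theta)$. Hence $yf'/f=-2+o(1)<0$. So in any case $D>f$ just after $Y$.

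By \eqref{om} and \eqref{Deq}, the pair $(-\omega,D-a)$ solves a linear system with positive off-diagonal coefficients. Its data at $Y$ are nonnegative, and the second equation has the positive source $\xi q(D-f)/(\beta y)$. Both components therefore become positive immediately.

\smallskip\noindent\textbf{Case 5: $Y>y_1$ and the state is in $E_1$.}
Here $\omega\le l=-10aY^{-1/b}$ and $Y^{1/b}\ge3-o(1)$. Thus
\[
y^{1-1/b}(y^{1/b}l)'=a-(3-1/b)l+(b-l)\xi\omega\le a\big(1+\tfrac{10}3-5+o(1)\big)<0 .
\]

\smallskip\noindent\textbf{Case 6: $Y>y_1$, $\omega=0$ and $D<a$.}
Then $\omega'>0$ by \eqref{om}.

\smallskip
This proves continuity. For (a), an exit with $k=0$ has $D\le0$, so it is not in $E_-$. If $\max(a,f)\le D\le\phi(k)$, then $k\ge13a$, so $f>a\ge\phi(k)$, which is absurd.

For (b), we are in Case 6 with $0\le\phi(k)<D<a$, so $l=k<13a$. By \eqref{lower} and \eqref{G},
\[
\theta^2\lesssim\cG\le(b-l)\xi k\le13aY^{1/b}.
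\]
Since $Y^{1/b}=(1+o(1))Y^2$ when $Y\le\gamma$, this gives $Y\ge\gamma^{0.49}\theta$.
\end{proof}

\subsection{The Extreme Values of the Central Density}
\begin{lemma}\label{right}
If $\theta=\gamma^{-2/9}$, then $Y\le2\gamma^{1/4}$.
\end{lemma}

\begin{proof}
Let $y_*=\gamma^{1/4}$, and suppose that $Y>2y_*$. Since $B'\le ay^2$ for $y>y_1$, on $[y_*,2y_*]$ we have
\[
\xi l\lesssim\theta/y_*+ay_*^2=o(1)\,\theta^2 .
\]
By \eqref{sum} and \eqref{lower}, $B+\beta A$ decreases by $\gtrsim\theta^2y_*^3$ on this interval. But $|A|+|B|\lesssim\theta y_*$ by \eqref{est2}. This is impossible, since $\theta y_*^2=\gamma^{5/18}$.
\end{proof}

\begin{lemma}\label{left}
If $\theta=\gamma^{-1/3}$, the trajectory does not exit through $E_1$.
\end{lemma}

\begin{proof}
Suppose that it does. Then $y_1<Y<\infty$ and $l(Y)<0$. Put
\[
p=R^{1/a}/y^2=\gamma H/y^2,\qquad \hat l=l/a .
\]
On $[y_1,Y]$, both $py^2$ and $p$ decrease. By \eqref{front} and \eqref{est3}, $H(y_1)\gtrsim\theta$, so $p(y_1)>1$. Let $y_2$ and $y_3$ be the last points of $[y_1,Y]$ with $p\ge\frac13$ and $p\ge\frac14$, respectively.

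\smallskip\noindent\textbf{Step 1: the size of $y_2$.}
On $[y_1,y_3]$ we have $y^2\le4\gamma H\lesssim\gamma\theta$. Hence $y\le\gamma$, $|\log p|\le CL$ and $|S|\le CaL$ there. Since $S$ is monotone, \eqref{AB} gives $B=B(y_1)+\tO(ay^3)$.

At $y_2$, either $B<0$, or $p=\frac13$ and \eqref{est3} gives $B\lesssim ay_2^3+\theta^2y_2$. In both cases $\theta\lesssim ay_2^3+\theta^2y_2$. Therefore
\begin{equation}\label{y2}
y_2\gtrsim\gamma^{2/9}.
\end{equation}

\smallskip\noindent\textbf{Step 2: a slowly varying quantity.}
On $[y_2/2,y_3]$, \eqref{y2} implies $\cG=o(1)\,ay^2$ and $-o(1)\le\hat l\lesssim1$. Dividing \eqref{kbound} by $ay^2$ and using $l\le k$, we get
\begin{equation}\label{lp}
\hat l\le2p+o(1).
\end{equation}
Let $\Phi=-\frac ba\log(1-l/b)-b\log p$. The terms containing $S'$ cancel in $\Phi'$, and
\begin{equation}\label{Phi}
\Phi=\hat l-\tfrac12\log p+o(1),\qquad
y\Phi'=\frac{b(1-3\hat l)}{b-l}+2b=2-3\hat l+o(1).
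\end{equation}

We claim that
\begin{equation}\label{claim}
\hat l(y_2)\ge2p(y_2)-0.01 .
\end{equation}
Assume not, and let $I=[y_2-\sqrt{y_2},y_2]$. By \eqref{Phi}, $\Phi$ varies by $o(1)$ on $I$. The function $\Psi(p)=2p-\frac12\log p$ is increasing for $p\ge\frac14$, and $p\ge p(y_2)$ on $I$. Thus
\[
\hat l-2p=\Phi-\Psi(p)+o(1)\le-0.01+o(1)\quad\text{on }I .
\]
Now \eqref{sum} gives $(B+\beta A)'\le-0.004\,ay^4$ on $I$. So $B+\beta A$ decreases by $\gtrsim ay_2^{9/2}$, while $|A|+|B|\lesssim\theta y_2$. This is impossible, because $ay_2^{7/2}\gtrsim\gamma^{-2/9}$ by \eqref{y2}. The claim follows.

\smallskip\noindent\textbf{Step 3: the contradiction.}
By \eqref{claim}, $l(y_2)>0$. Hence $y_2<Y$, $p(y_2)=\frac13$ and $y_3\le2y_2$. On $[y_2,y_3]$, \eqref{lp} gives $\hat l\le\frac23+o(1)$. So $\Phi(y_3)\ge\Phi(y_2)-o(1)$ by \eqref{Phi}. It follows that
\[
\hat l(y_3)\ge\tfrac23-0.01-\tfrac12\log\tfrac43-o(1)>0.51 .
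\]
In particular $y_3<Y$, so $p(y_3)=\frac14$. This contradicts \eqref{lp}.
\end{proof}

\subsection{Selection of the Parameters}
\begin{proof}[Proof of Proposition \ref{profile}]
Suppose that $Y<\infty$ on all of $\mathcal D$. Let $K_\pm$ be the set of parameters whose state at $Y$ lies in $E_\pm$. Let
\begin{align*}
K_0&=\{\omega(Y)=0,\ Y\ge\gamma^{0.49}\theta\}\cup\{\theta=\gamma^{-1/3}\},\\
K_1&=\{\text{the state at $Y$ lies in }E_1\}\cup\{\theta=\gamma^{-2/9}\}.
\end{align*}
By Lemma \ref{cont}, these four sets are closed, they cover $\mathcal D$, and $K_+\cap K_-=\emptyset$. The side $k_0=0$ lies in $K_+$, and the side $k_0=a/3$ lies in $K_-$.

If $\omega(Y)=0$, then $l=k\ge0$ at $Y$, so the state is not in $E_1$. Together with Lemmas \ref{right} and \ref{left}, this shows that $K_0\cap K_1=\emptyset$.

By the Poincar\'e--Miranda theorem (Lemma \ref{PM}), the functions
\[
\dist(\cdot,K_+)-\dist(\cdot,K_-),\qquad \dist(\cdot,K_0)-\dist(\cdot,K_1)
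\]
have a common zero. Such a point lies in none of the four sets, a contradiction.

Hence $Y=\infty$ for some parameter, necessarily with $0<k_0<a/3$. The bound on $k$ and $l$ is \eqref{est2}. Since $l/y$ is integrable at infinity, \eqref{mass} shows that $y^{a/b}R$ has a positive limit.
\end{proof}

\section{Stability Analysis}\label{S4}
Let $\bar Z=(\log\bar\rho,\bar v)$ be the solution of \eqref{eff} given by \eqref{ansatz} and Proposition \ref{profile}.

\subsection{Regularity and Weighted Spaces}
\begin{lemma}\label{smooth}
The solution $\bar Z$ extends smoothly to $\{t\le0\}\setminus\{(0,0)\}$.
\end{lemma}

\begin{proof}
Only points $(0,x)$ with $x\ne0$ need attention. Near such a point, Proposition \ref{profile} shows that $\log\bar\rho$ is continuous up to $t=0$ and that $\bar u$ and $\bar v$ are bounded. So $\nabla\log\bar\rho=\bar\rho^{1-\alpha}(\bar v-\bar u)$ is bounded as well.

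By \eqref{rad}, the radial component of $\bar v$ solves a scalar linear parabolic equation with bounded coefficients, bounded source and continuous leading coefficient. The interior $W^{2,1}_p$ estimate (Lemma \ref{par}) shows that $\bar v$ and $\nabla\bar v$ are H\"older continuous up to $t=0$. The same estimate then applies to the first equation of \eqref{eff}. Iterating the Schauder estimates gives all higher derivatives.
\end{proof}

For a perturbation $z=(z^0,z')\in\R\times\R^3$ and $r>0$, define
\[
z_r(t,x)=(z^0,r^{1/b-1}z')(r^{1/b}t,rx).
\]
By self-similarity, $\bar Z+z$ solves \eqref{eff} if and only if $\bar Z+z_r$ does. The linearized operator $\cP=\partial_t-\cF'(\bar Z)$ satisfies $\cP z_r=r^{1/b}(\cP z)_r$. Put
\[
\ell=\max\{|x|,|t|^b\},\qquad |z|_*=|z^0|+\ell^{1/b-1}|z'| .
\]
For an interval $I\subset(-\infty,0)$, let $Q_r=\{\frac12<\ell<2,\ r^{1/b}t\in I\}$. For $m>0$ define
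\[
\|z\|_{\cX^m(I)}=\sup_{r>0}r^{-m}\|z_r\|_{\cC^2(Q_r)},\qquad
\|h\|_{\cY^m(I)}=\sup_{r>0}r^{1/b-m}\|h_r\|_{\cC^0(Q_r)} .
\]
For data at $t=-1$ we use the Banach space $\cW^m$ with norm
\[
\|z\|_{\cW^m}=\|z\|_{C^{5/2}(B_2)}+\sup_{r\ge1}r^{-m}\|z_r\|_{C^{5/2}(B_2\setminus B_{1/2})} .
\]

\begin{lemma}\label{apriori}
Let $m>0$ and $I=[-1,t_1]$, with $t_1<0$. For $h\in\cY^m(I)$ and $z(-1)\in\cW^m$, the equation $\cP z=h$ has a unique solution in $\cX^m(I)$, and it depends boundedly on the data. Moreover, there are $C$ and $M$, independent of $t_1$, such that
\begin{equation}\label{AP}
\|z\|_{\cX^m(I)}\le C\Big(\|z(-1)\|_{\cW^m}+\|h\|_{\cY^m(I)}
+\sup_{t\in I,\ |x|\le M|t|^b}\ell^{-m}|z|_*\Big).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{smooth}, $\cP$ is uniformly parabolic, with smooth bounded coefficients, on $\{t<0,\ \frac14<\ell<4\}$. Apply the local Schauder estimate to each $z_r$. This gives \eqref{AP} with the supremum taken over all of $I\times\R^3$.

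Let $M\ge1$ and $|x|>M|t|^b$, and put $t'=\max\{-1,-(|x|/M)^{1/b}\}$. On the segment $[t',t]\times\{x\}$ we have $\ell=|x|$ and $|\partial_tz|_*\le|x|^{m-1/b}\|z\|_{\cX^m}$, up to a constant. Hence
\[
|x|^{-m}|z(t,x)|_*\le|x|^{-m}|z(t',x)|_*+CM^{-1/b}\|z\|_{\cX^m}.
\]
The point $(t',x)$ lies on the initial slice or on $\{|x|=M|t|^b\}$. For large $M$ the last term is absorbed, and \eqref{AP} follows.

For fixed $t_1$ we have $|\partial_tz|_*\le C(t_1)\ell^m\|z\|_{\cX^m}$. On a short time interval, the supremum in the Schauder estimate is thus bounded by the initial norm plus a small multiple of $\|z\|_{\cX^m}$. Iterating in time bounds $z$ by the data, and gives uniqueness.

For existence, multiply the data by $\chi_{N/4}$ and solve the Dirichlet problem in $B_N$. The boundary Schauder estimate, rescaled by $N$, shows that the same bound holds uniformly in $N$. Now let $N\to\infty$ along a subsequence.
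\end{proof}

\subsection{Control of the Unstable Component}
\begin{proposition}\label{inverse}
There are $m\in(0,1)$, a finite-dimensional space $\cV_1\subset C_c^\infty(\R^3;\R^4)$, and a bounded linear map $\cR:\cY^m([-1,0))\to\cX^m([-1,0))$ such that
\[
\cP\cR h=h,\qquad (\cR h)(-1)\in\cV_1 .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: spectral splitting.}
Let $t_n=-2^{-n/b}$. Define $\cS$ on $\cW^1$ by $\cS z(-1)=z_{1/2}(-1)$, where $\cP z=0$. Then $\cS^nz(-1)=z_{2^{-n}}(-1)$. By \eqref{AP} with $m=1$,
\begin{equation}\label{DF}
\|\cS^nz(-1)\|_{\cW^1}\le C2^{-n}\|z(-1)\|_{\cW^1}+C_n\sup_{\Gamma_n}|z|,
\end{equation}
where $\Gamma_n=\{-1\le t\le t_n,\ |x|\le M|t|^b\}$ and $C$ does not depend on $n$. The map $z(-1)\mapsto z|_{\Gamma_n}\in C(\Gamma_n)$ is compact by the Arzel\`a--Ascoli theorem.

By Lemma \ref{Nuss}, we can choose $m\in(0,1)$ such that the circle of radius $2^{-m}$ misses the spectrum of $\cS$. The spectral projection $\Pi$ for the exterior of this circle has finite rank. For some $\delta'>0$,
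\begin{equation}\label{dich}
\|\cS^n(1-\Pi)\|\le C2^{-n(m+\delta')},\qquad \|\cS^{-n}\Pi\|\le C2^{n(m-\delta')} .
\end{equation}

\smallskip\noindent\textbf{Step 2: compactly supported corrections.}
Let $\varphi$ be in the range of $\Pi$. Choose $\varphi_j\in C_c^\infty$, bounded in $\cW^1$, that converge to $\varphi$ locally uniformly. By compactness and uniqueness, the solutions with data $\varphi-\varphi_j$ tend to zero on each $\Gamma_n$. By \eqref{DF} and \eqref{dich},
\[
\limsup_{j\to\infty}\|\Pi(\varphi-\varphi_j)\|\le C2^{nm}2^{-n}\qquad\text{for every }n .
\]
So $\Pi(C_c^\infty)$ is dense in the finite-dimensional range of $\Pi$, and hence equal to it. Choose $\cV_1\subset C_c^\infty$ that $\Pi$ maps bijectively onto this range.

\smallskip\noindent\textbf{Step 3: the inverse.}
Let $\|h\|_{\cY^m}\le1$. If $\cP z=h$, then $w_n=z_{2^{-n}}(-1)$ satisfies $w_{n+1}=\cS w_n+\tilde h_n$, where $\tilde h_n$ is linear in $h$. Lemma \ref{apriori} on $[-1,t_1]$ gives $\|\tilde h_n\|_{\cW^1}\le C2^{-nm}$. Choose $w_0\in\cV_1$ with
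\[
\Pi w_0=-\sum_{j\ge0}\cS^{-j-1}\Pi\tilde h_j ,
\]
and let $z=\cR h$ be the solution with $z(-1)=w_0$. Then
\begin{align*}
\Pi w_n&=-\sum_{j\ge n}\cS^{n-j-1}\Pi\tilde h_j,\\
(1-\Pi)w_n&=\cS^n(1-\Pi)w_0+\sum_{j<n}\cS^{n-j-1}(1-\Pi)\tilde h_j .
\end{align*}
By \eqref{dich}, $\|w_n\|_{\cW^1}\le C2^{-nm}$. Applying Lemma \ref{apriori} to $z_{2^{-n}}$ on $[-1,t_1]$, for each $n$, gives $\ell^{-m}|z|_*\le C$ on $\{|x|\le M|t|^b\}$.

Since $w_0\in\cW^m$, we have $z\in\cX^m([-1,t_n])$ for every $n$. Now \eqref{AP} bounds these norms uniformly in $n$.
\end{proof}

By scaling, Proposition \ref{inverse} holds on $[-T,0)$ with the same $m$ and the same bound. We call the resulting operator $\cR_T$. Its initial values lie in a finite-dimensional space $\cV_T\subset C_c^\infty(B_{CT^b})$.

\subsection{The Truncated Profile}
Let
\[
Z^\flat=\chi_8\bar Z+(1-\chi_8)(\log\rho_*,0),\qquad e=\partial_tZ^\flat-\cF(Z^\flat).
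\]
By Lemma \ref{smooth}, $e$ is smooth on $[-1,0]\times\R^3$, and it is supported in $8\le|x|\le16$. Put
\[
Z^\circ=Z^\flat-\int_0^te\,ds,\qquad
e^\circ=\partial_tZ^\circ-\cF(Z^\circ)=\cF(Z^\flat)-\cF(Z^\circ).
\]
Then $Z^\circ=\bar Z$ for $|x|\le8$, and $Z^\circ=(\log\rho_*,0)$ for $|x|\ge16$. The error $e^\circ$ is smooth, is supported in the same annulus, and vanishes at $t=0$.

Let $\cP^\circ=\partial_t-\cF'(Z^\circ)$. On $[-T,0)\times\R^3$ define
\[
\|z\|_{\cX}=\|\chi_4z\|_{\cX^m}+\|(1-\chi_{1/2})z\|_{\cC^2},\qquad
\|h\|_{\cY}=\|\chi_4h\|_{\cY^m}+\|(1-\chi_{1/2})h\|_{\cC^0} .
\]
Then
\begin{equation}\label{error}
\|e^\circ\|_{\cY}\le CT^{3/4}.
\end{equation}

\begin{lemma}\label{glue}
For small $T$, the operator $\cP^\circ$ has a right inverse $\cR^\circ:\cY\to\cX$, bounded uniformly in $T$, such that $(\cR^\circ h)(-T)\in\cV_T$.
\end{lemma}

\begin{proof}
Fix a uniformly parabolic operator $\cP^{\rm out}$, with smooth bounded coefficients, that equals $\cP^\circ$ for $|x|\ge1$. Let $z^{\rm in}=\cR_T(\chi_2h)$, and solve
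\[
\cP^{\rm out}z^{\rm out}=(1-\chi_2)h,\qquad z^{\rm out}(-T)=0 .
\]
Then $z=\chi_4z^{\rm in}+(1-\chi_1)z^{\rm out}$ satisfies $\|z\|_{\cX}\le C\|h\|_{\cY}$, $z(-T)\in\cV_T$, and
\[
\cP^\circ z=h+[\cP^\circ,\chi_4]z^{\rm in}-[\cP^\circ,\chi_1]z^{\rm out}.
\]
The commutators are first-order operators supported in $1\le|x|\le8$. There, $z^{\rm in}$ and $z^{\rm out}$ are bounded in $\cC^2$ by $C\|h\|_{\cY}$ and vanish at $t=-T$. So the commutator terms have $\cY$ norm at most $CT^{1/4}\|h\|_{\cY}$. A Neumann series gives $\cR^\circ$.
\end{proof}

\section{Proof of the Implosion}\label{S5}
\subsection{Proof of Theorem \ref{main}}
Part (i) follows from Proposition \ref{profile}, with $\bar R(x)=R(|x|)$ and $\bar U(x)=-l(|x|)x$.

For (ii) and (iii) we work on the time interval $[-T,0)$. The function $Z^\circ+z$ solves \eqref{eff} if and only if
\[
\cP^\circ z=\cN(z)-e^\circ,\qquad \cN(z)=\cF(Z^\circ+z)-\cF(Z^\circ)-\cF'(Z^\circ)z .
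\]
The map $\cF$ is smooth from $\cC^2$ to $\cC^0$. On $|x|\le8$ we have $r^{1/b}\cN(z)_r=\cN(z_r)$, and only scales $r\le16$ occur, for which $r^{2m}\le Cr^m$. Hence, on the unit ball of $\cX$ and uniformly in $T$,
\begin{equation}\label{quad}
\|\cN(z)-\cN(\tilde z)\|_{\cY}\le C(\|z\|_{\cX}+\|\tilde z\|_{\cX})\|z-\tilde z\|_{\cX}.
\end{equation}

Let $\zeta(t)$ be smooth, with $\zeta(-T)=1$ and $\zeta=0$ for $t\ge-T/2$. Given $z_0\in C_c^\infty$, we look for $z=\zeta z_0+\hat z$ with
\[
\hat z=\cR^\circ\big(\cN(\zeta z_0+\hat z)-e^\circ-\cP^\circ(\zeta z_0)\big).
\]
Take first $T$ small, and then $\|z_0\|_{C^3}$ small. By \eqref{error}, \eqref{quad} and Lemma \ref{glue}, the right-hand side is a contraction on a small ball of $\cX$. Its fixed point gives a solution $Z=Z^\circ+z$ of \eqref{eff} with
\[
Z(-T)=Z^\circ(-T)+z_0+\hat z(-T),\qquad \hat z(-T)\in\cV_T .
\]
These data are smooth and equal $(\log\rho_*,0)$ outside a ball. So $\rho_0-\rho_*$ and $u_0=v_0-\rho_0^{\alpha-1}\nabla\log\rho_0$ belong to $C_c^\infty$, and $\inf\rho_0>0$.

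Let $t'<0$. On $[-T,t']\times\R^3$ the solution is bounded in $\cC^2$, and the Schauder estimates bound all its derivatives. The difference $Z-(\log\rho_*,0)$ solves a homogeneous linear parabolic system with smooth bounded coefficients and compactly supported data. It therefore belongs to $C([-T,t'];H^K)$ for all $K$. The solution is unique in this class, since the difference of two solutions solves a linear parabolic system with zero data.

Now let $r=(-t)^b$. Since $z\in\cX$, we have $z_r(-1)=O(r^m)$ in $C^2_{\rm loc}(\R^3)$ as $t\to0^-$. Thus the rescaled $(\log\rho,v)$ converges to the profile in $C^2_{\rm loc}$. Since $u=v-\rho^{\alpha-1}\nabla\log\rho$, this proves \eqref{conv} after a shift of time.

The rescaled fields $u$, $v_+$ and $v_-$ converge to
\[
-lx,\qquad -kx,\qquad -\big((1-\beta)l+\beta k\big)x .
\]
None of these vanishes identically, because $l(0)>0$ and $k(0)>0$. As $a>0$ and $b<1$, all the blow-up statements follow.

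Taking $z_0=0$ gives (ii). Indeed, $\bar Z$ and the cutoffs are spherically symmetric, so Section \ref{S4} and the fixed point argument can be carried out in the closed subspaces of spherically symmetric functions. Carrying them out without symmetry gives (iii), with $\cV$ the sum of the two spaces $\cV_T$ so obtained. \qed

\subsection{Proof of Corollary \ref{cor}}
We may assume $\gamma_0\ge1$. For $\alpha\le1$, the hypothesis of Theorem \ref{main} then reduces to $\gamma\ge\gamma_0$. The data in (ii) differ from $(\rho_*,0)$ by smooth compactly supported functions and have positive density. Their relative energy is therefore finite. \qed

\section{Appendix}
\subsection{Basic Lemmas}
\begin{lemma}[Poincar\'e--Miranda]\label{PM}
Let $F_1,F_2$ be continuous on a closed rectangle. Suppose that $F_1$ has opposite signs on one pair of opposite sides, and that $F_2$ has opposite signs on the other pair. Then $F_1$ and $F_2$ have a common zero.
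\end{lemma}

\begin{lemma}[Linear parabolic theory {\cite[Chapters IV and VII]{LSU}}, \cite{Sch}]\label{par}
Consider a linear second-order system $\cP z=h$ on a bounded time interval. Assume that its coefficients are bounded in $\cC^0$ and that it satisfies the Legendre--Hadamard condition uniformly.
\begin{enumerate}
\item[(a)] The Cauchy problem, and the Dirichlet problem in a ball with compatible data, are uniquely solvable in $\cC^2$ for $h\in\cC^0$ and initial data in $C^{5/2}$.
\item[(b)] The $\cC^2$ norm of $z$ on a cylinder is bounded by the $\cC^0$ norm of $h$ and the supremum of $|z|$ on a larger cylinder with the same top. If the larger cylinder meets the initial slice, one adds the $C^{5/2}$ norm of the data there. The same holds up to a smooth boundary on which $z=0$. The constants stay bounded when the time interval shrinks, and higher-order versions hold for smoother coefficients.
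\item[(c)] For a scalar uniformly parabolic equation with continuous leading coefficients and bounded lower-order coefficients, the corresponding interior estimate holds in $W^{2,1}_p$, with $h\in L^p$ and $1<p<\infty$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Nussbaum \cite{Nus}, Hennion \cite{Hen}]\label{Nuss}
Let $\cS$ be a bounded operator on a Banach space. Suppose that
\[
\|\cS^nz\|\le C\varrho^n\|z\|+\|\mathcal K_nz\|\qquad\text{for all }n\text{ and }z,
\]
where each $\mathcal K_n$ is a compact operator into some Banach space. Then, for every $\varrho'>\varrho$, the spectrum of $\cS$ outside the disc of radius $\varrho'$ consists of finitely many eigenvalues of finite algebraic multiplicity.
\end{lemma}

\end{document}
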